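\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\def\vs{\vspace{0.3cm}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\HH{\mathcal{H}}
\def\OO{\mathcal{O}}
\def\Bir{\mathsf{Bir}}
\def\Homeo{\mathsf{Homeo}}
\def\GL{\mathsf{GL}}
\def\PGL{\mathsf{PGL}}
\def\PSL{\mathsf{PSL}}
\def\SL{\mathsf{SL}}

\begin{document}

\title{The \textsc{Cremona} group does not act on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every action of the complex plane \textsc{Cremona} group by
homeomorphisms of a compact manifold, of any dimension, is trivial, and that no
real or complex \textsc{Cremona} group of rank at least two acts faithfully on
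such a manifold.
\end{abstract}

\vspace{3mm}

\noindent The \textsc{Cremona} group of rank $n$ over a field $k$ is the group
$\Bir(\P^n_k)$ of birational self-maps of $\P^n_k$ defined over $k$. It contains
the linear group $\PGL_{n+1}(k)$. Its other elements are not defined everywhere,
so it does not act on the points of $\P^n_k$. In the plane, the simplest of them
is $\sigma=(yz:xz:xy)$.

\begin{thm}[\textsc{Noether}, \textsc{Castelnuovo}; see \cite{AC}]\label{noether}
{\sl Every element of $\Bir(\P^2_\C)$ is a product of linear maps and copies of
$\sigma$.}
\end{thm}

\noindent The group $\Bir(\P^2_\C)$ is not linear (\cite{CD,Co}). Its
endomorphisms are known (\cite{De}), and it has birational actions in higher
dimension (\cite{Gi2,Ur}). Some of its large subgroups act on manifolds:
$\PGL_3(\C)$ acts on $\P^2(\C)$, and the real maps without real base points form
a dense group of diffeomorphisms of $\P^2(\R)$ (\cite{KM}). Does the whole group
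act on some compact manifold? The corresponding problem for groups of
diffeomorphisms and of homeomorphisms is treated in \cite{Hu,CM}. For the
\textsc{Cremona} group we know of no published answer, even for smooth actions.
The finite subgroups, taken one at a time, give no obstruction. They have abelian
subgroups of bounded index and bounded rank (\cite{Se,Be}), so they all embed in
a single $\GL_N(\C)$ and all act on a single sphere.

\noindent Below, manifolds are topological, Hausdorff and second countable, and
have no boundary unless we say otherwise. No continuity is required of
homomorphisms. We prove:

\begin{thm}\label{main}
{\sl Let $M$ be a connected manifold of dimension $d$ and let
$\rho\colon\Bir(\P^2_\C)\to\Homeo(M)$ be a homomorphism. Assume that, for one
prime $p>2(d+1)^3$, the induced action on $H_*(M;\F_p)$ has finite image. Then
$\rho$ is trivial.}
\end{thm}

\noindent This answers the question.

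\begin{cor}\label{compact}
{\sl Every homomorphism from $\Bir(\P^2_\C)$ to one of the following groups is
trivial:
\begin{itemize}
\item[(a)] $\Homeo(M)$, where $M$ is a manifold, possibly with boundary, whose
homology is finitely generated, for instance a compact manifold or $\R^N$;
\item[(b)] the group of homeomorphisms homotopic to the identity of an arbitrary
manifold.
\end{itemize}}
\end{cor}

\noindent In particular there is no non-trivial homomorphism from
$\Bir(\P^2_\C)$ to the group of holomorphic automorphisms of $\C^N$, whatever $N$
is. Theorem \ref{main} follows from a statement that covers all ranks and other
fields.

\begin{thm}\label{general}
{\sl Let $k$ be a field, $n\geq2$, $M$ a connected manifold of dimension $d$, and
$\rho\colon\Bir(\P^n_k)\to\Homeo(M)$ a homomorphism. Assume that there is a prime
$p>2(d+1)^3$, different from the characteristic of $k$, such that
\begin{itemize}
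\item[(i)] $\zeta+\zeta^{-1}\in k$, where $\zeta$ is a primitive $p$-th root of
unity;
\item[(ii)] the induced action on $H_*(M;\F_p)$ has finite image.
\end{itemize}
Then the kernel of $\rho$ contains $\PSL_{n+1}(k)$.}
\end{thm}

\begin{cor}\label{real}
{\sl If $n\geq 2$ and $k$ is algebraically closed or contains $\R$, then
$\Bir(\P^n_k)$ has no faithful action on a connected manifold with finitely
generated homology. Every action of $\Bir(\P^2_\R)$ on a closed connected manifold
factors through a finite elementary abelian $2$-group.}
\end{cor}

\noindent These statements cannot be strengthened in the obvious ways. The group
$\Bir(\P^1_\C)$ acts on the $2$-sphere. The groups $\Bir(\P^2_\R)$ and
$\Bir(\P^n_\C)$, $n\geq3$, map onto $\Z/2\Z$ (\cite{Zi,BLZ}). Hypothesis (ii) is
needed, since the countable group $\Bir(\P^2_{\overline\Q})$ is the deck group of
a connected covering of the plane minus an infinite closed discrete set. Finally,
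the real versions of the generators in Theorem \ref{noether} do act:

\begin{pro}\label{five}
{\sl The subgroup of $\Bir(\P^2_\R)$ generated by $\PGL_3(\R)$ and $\sigma$ acts
faithfully on $\R^5$ by real analytic diffeomorphisms, hence on the $5$-sphere by
homeomorphisms.}
\end{pro}

\noindent We do not decide whether $\Bir(\P^2_\Q)$ acts faithfully on a compact
manifold, nor whether (ii) can be dropped when $k=\C$.

\vs

\noindent The obstruction comes from the $p$-torsion of a two-dimensional torus,
together with the monomial maps that normalise it. It takes the following form.

\begin{pro}\label{key}
{\sl Let $M$ be a connected manifold of dimension $d$ and let $p>2(d+1)^3$ be a
prime. Let $G$ be a group generated by a normal subgroup $A\simeq(\Z/p\Z)^2$ and
two elements $u$, $v$ that act on $A$, by conjugation, through the matrices
$$\begin{pmatrix}1&2\\0&1\end{pmatrix}\qquad\text{and}\qquad
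\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
If $G$ acts on $M$ by homeomorphisms, and acts trivially on $H_*(M;\F_p)$, then
$A$ acts trivially on $M$.}
\end{pro}

\noindent The monomial action on the real $2$-torus shows the role of the
homological hypothesis. Playing a finite $p$-group against its normaliser is a
familiar way to rule out actions on spheres and acyclic manifolds (see
\cite{BV}). Equivariant cohomology is used in \cite{MS,CMPS} to bound the rank and
the number of stabilisers of a $p$-group in terms of the \textsc{Betti} numbers of
$M$. Here we study the equivariant cohomology as a representation of the
normaliser. This excludes free actions too, and gives a bound that depends only on
the dimension. We need the following classical facts, in which $M^L$ is the fixed
set of $L$ and $\dim$ is the cohomological dimension over $\F_p$.

\begin{thm}[\textsc{Smith}, \textsc{Borel}; {\cite[Chapters I, V and XIII]{Bo}}]
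\label{borel}
{\sl Let $A$ be an elementary abelian $p$-group acting on a connected manifold $M$
of dimension $d$. For every subgroup $L$ of $A$, the components of $M^L$ are open
in $M^L$ and are $\F_p$-cohomology manifolds. Let $C$ be a component of $M^A$ and
let $C_L$ be the component of $M^L$ containing it. Then $\dim C\leq\dim C_L$, with
equality only if $C=C_L$, and
$$d-\dim C=\sum_{[A:L]=p}(\dim C_L-\dim C).$$}
\end{thm}

\vs

\begin{proof}[{\sl Proof of Proposition \ref{key}}]
We may assume $d\geq1$. The two matrices have order $p$ and generate
$\SL_2(\F_p)$, so $G$ permutes transitively the $p+1$ subgroups of order $p$ of
$A$. We call these subgroups \emph{lines}. Put $V=H^1(A;\F_p)$. As a $G$-module,
\begin{equation}\label{cohA}
H^a(A):=H^a(A;\F_p)=\bigoplus_{\varepsilon+2m=a}\Lambda^\varepsilon V\otimes S^mV,
\end{equation}
where the symmetric algebra is generated by the \textsc{Bockstein} classes. For
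each line $L$, choose a non-zero element of $V$ vanishing on $L$ and let
$\ell_L\in H^2(A)$ be its \textsc{Bockstein} class.\vs

\noindent{\sl 1. Equivariant cohomology.} We refer to \cite{Br} for sheaf
cohomology with compact supports. Let $\OO$ be the orientation sheaf of $M$ with
coefficients in $\F_p$. \textsc{Poincar\'e} duality gives isomorphisms
$H^b_c(M;\OO)\simeq H_{d-b}(M;\F_p)$ that commute with homeomorphisms. Hence $G$
acts trivially on $H^*_c(M;\OO)$, and $H^d_c(M;\OO)\neq0$.

\noindent The group $G$ acts on the \textsc{Godement} resolution
$\mathcal C^\bullet$ of $\OO$. For a locally closed $A$-invariant subset $Y$ of
$M$, let $\HH^*(Y)$ be the hypercohomology of $A$ with coefficients in the complex
$\Gamma_c(Y,\mathcal C^\bullet|_Y)$. This is the equivariant cohomology of $Y$ with
compact supports and coefficients in $\OO$. It is a module over $H^*(A)$, and it
turns disjoint unions of open subsets into direct sums. Each $g\in G$ induces an
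isomorphism $\HH^*(Y)\to\HH^*(gY)$. The following standard properties hold,
compatibly with these structures.
\begin{itemize}
\item[(P1)] If $Z\subset Y$ is closed and $A$-invariant, there is a natural exact
sequence
$$\cdots\to\HH^i(Y\setminus Z)\to\HH^i(Y)\to\HH^i(Z)
\to\HH^{i+1}(Y\setminus Z)\to\cdots$$
\item[(P2)] There is a $G$-equivariant spectral sequence
$$E_2^{a,b}=H^a(A)\otimes H^b_c(M;\OO)\ \Longrightarrow\ \HH^{a+b}(M),$$
and $E_2^{a,b}=0$ unless $0\leq b\leq d$.
\item[(P3)] Suppose that $A=L\times B$, where $L$ acts trivially on $Y$ and $B$
acts freely on $Y$. Then
$$\HH^*(Y)\simeq H^*(L)\otimes H^*_c(Y/B;\OO/B),$$
the classes inflated from $A/L\simeq B$ act through the second factor, and this
factor vanishes in degrees greater than $d$.
\end{itemize}
In (P3), the group $L$ acts on the stalks of $\OO|_Y$ by signs, hence trivially
because $p$ is odd; the formula is then the \textsc{K\"unneth} formula. The
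vanishing holds because $Y/B$ is locally homeomorphic to $Y$. We use (P3) in three
cases:
\begin{itemize}
\item[--] if $A$ acts freely on $Y$, then $\HH^i(Y)=0$ for $i>d$;
\item[--] if every point of $Y$ has the line $L$ as its stabiliser, then
$\ell_L^{\,d}$ annihilates $\HH^*(Y)$, since $2d>d$;
\item[--] if $A$ acts trivially on $Y$, then
$\HH^*(Y)=H^*(A)\otimes H_c^*(Y;\OO)$.
\end{itemize}\vs

\noindent{\sl 2. For $g\in\{u,v\}$ and $i\leq 2d^2+d$ we have
\begin{equation}\label{nil}
(g-1)^{p-1}=0\quad\text{on }\HH^i(M).
\end{equation}}
Indeed $(g-1)^2=0$ on $V$. So $V^{\otimes r}$ has a filtration with $r+1$
quotients, on each of which $g$ acts trivially. By (\ref{cohA}), $H^a(A)$ is a sum
of quotients of modules $V^{\otimes r}$ with $r\leq a$, so $(g-1)^{a+1}$ annihilates
it. Since $g$ acts trivially on $H_c^*(M;\OO)$, the operator $(g-1)^{i+1}$
annihilates every $E_\infty^{a,b}$ with $a+b=i$. At most $d+1$ of these terms are
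non-zero. Therefore $(g-1)^{(d+1)(i+1)}=0$ on $\HH^i(M)$. It remains to note that
$$(d+1)(i+1)\leq(d+1)(2d^2+d+1)\leq2(d+1)^3\leq p-1.$$\vs

\noindent{\sl 3. There is an integer $i$ with $2d\leq i\leq3d$ and
$\HH^i(M)\neq0$.} Let $b\leq d$ be the least integer such that
$H^b_c(M;\OO)\neq0$. We show that $E_\infty^{2d,b}\neq0$.

\noindent Call an $\F_p[G]$-module \emph{small} if all its simple subquotients have
dimension at most $d$. Submodules, quotients, extensions and direct sums of small
modules are small. We claim that $H^a(A)$ is small for $a\leq2d-2$. Consider a
summand $\Lambda^\varepsilon V\otimes S^mV$ in (\ref{cohA}). If $\varepsilon$ is
$0$ or $2$, its dimension is $m+1\leq d$. If $\varepsilon=1$, then $m\leq d-2$, and
$V\otimes S^mV$ is an extension of $S^{m+1}V$ by $\Lambda^2V\otimes S^{m-1}V$; both
have dimension at most $d$. This proves the claim. Consequently $E_r^{a,b'}$ is
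small for all $r\geq2$, all $b'$ and all $a\leq2d-2$.

\noindent By the choice of $b$, the differentials leaving $E_r^{2d,b}$ are zero.
Those that arrive there come from the small modules $E_r^{2d-r,\,b+r-1}$, $r\geq2$.
If $E_\infty^{2d,b}$ were zero, $E_2^{2d,b}$ would therefore be small. But it
contains a copy of $S^dV$. This module has dimension $d+1$, and it is a simple
$\SL_2(\F_p)$-module because $d\leq p-1$. So $i=2d+b$ is as required.\vs

\noindent{\sl 4.} Assume now that $A$ acts non-trivially. Put
$$F=M^A,\qquad U=M\setminus F,\qquad U_L=M^L\setminus F\quad
\text{for each line }L.$$
The set $F$ may be empty. The $U_L$ are finitely many disjoint closed subsets of
$U$, and $A$ acts freely on the complement of their union. By (P1) and (P3),
restriction gives $G$-equivariant isomorphisms
\begin{equation}\label{split}
\HH^i(U)\simeq\bigoplus_L\HH^i(U_L)\qquad(i>d).
\end{equation}

\noindent{\sl 4.a. We show that $\HH^*(F)=0$.} The components of $F$ are open in
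$F$, so
$$\HH^*(F)=\bigoplus_C H^*(A)\otimes H^*_c(C;\OO),$$
where $C$ runs through these components. Suppose that for some $C$ there is a
non-zero class $z\in H^j_c(C;\OO)$. Then $j\leq d$. Let $S(C)$ be the set of lines
$L$ such that $\dim C_L>\dim C$. Since $C\neq M$, Theorem \ref{borel} gives
$\dim C<d$ and
$$1\leq|S(C)|\leq d.$$
It also shows that $C$ is open and closed in $M^L$ for every line $L\notin S(C)$.
Set
$$e=\prod_{L\in S(C)}\ell_L^{\,d}\in H^*(A).$$
As $e$ is a non-zero element of the symmetric algebra, $ez=e\otimes z$ is a
non-zero element of $\HH^*(F)$. Its degree $i$ satisfies $2d\leq i\leq2d^2+d$.

\noindent Let $\delta$ and $\delta_L$ be the connecting homomorphisms of (P1) for
$F\subset M$ and for $F\subset M^L$. The restriction of $\delta(ez)$ to $U_L$ is
$\delta_L(ez)=e\,\delta_L(z)$. If $L\in S(C)$, this is zero because
$\ell_L^{\,d}$ annihilates $\HH^*(U_L)$. If $L\notin S(C)$, it is zero because $z$
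extends by zero from $C$ to $M^L$. So $\delta(ez)=0$ by (\ref{split}). Hence there
is a class $y\in\HH^i(M)$ whose restriction is $ez$ on $C$ and zero on all other
components of $F$.

\noindent The set $S(C)$ is non-empty and has fewer than $p+1$ elements, so some
$g\in\{u,v\}$ does not preserve it. Since $g$ induces a permutation of order $p$ of
the lines, none of $g,g^2,\dots,g^{p-1}$ preserves $S(C)$. Now
$S(g^sC)=g^sS(C)$, so $g^sC\neq C$ for $1\leq s\leq p-1$. For these $s$ the class
$g^sy$ restricts to zero on $C$. By the binomial formula, the restriction of
$(g-1)^{p-1}y$ to $C$ is $ez\neq0$. This contradicts (\ref{nil}).\vs

\noindent{\sl 4.b. Conclusion.} By 4.a and (P1) we have $\HH^*(M)\simeq\HH^*(U)$.
Take the integer $i$ of step 3; it satisfies $d<i\leq2d^2+d$. By (\ref{split}),
$$0\neq\HH^i(M)\simeq\bigoplus_L\HH^i(U_L),$$
and $G$ permutes the summands as it permutes the lines. Choose a non-zero class $y$
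in one summand $\HH^i(U_L)$, and an element $g\in\{u,v\}$ that moves $L$. The
classes $y,gy,\dots,g^{p-1}y$ lie in distinct summands, so $(g-1)^{p-1}y\neq0$. This
again contradicts (\ref{nil}). Hence $A$ acts trivially.
\end{proof}

\begin{proof}[{\sl Proof of Theorem \ref{general}}]
{\sl 1.} Put $t=\zeta+\zeta^{-1}$. The algebra $E=k[X]/(X^2-tX+1)$ is \'etale,
because $\zeta\neq\zeta^{-1}$. Its elements of norm one form a one-dimensional
$k$-torus $T$, and the class $\xi$ of $X$ is a point of order $p$ of $T(k)$. As a
variety, $T$ is the conic $a^2+tab+b^2=1$. Its projective closure is smooth and has
a $k$-point, so $T$ is an open subset of $\P^1_k$. An affine coordinate on this line
identifies the function field of $T\times T\times\mathbb A^{n-2}$ with the function
field $k(x_1,\dots,x_n)$ of $\P^n_k$. In this way we regard automorphisms of
$T\times T\times\mathbb A^{n-2}$ as elements of $\Bir(\P^n_k)$.

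\noindent Let $A$ be the group of translations by
$\langle\xi\rangle\times\langle\xi\rangle$. Using the group law of $T$, set
$$u(z,w,y)=(zw^2,w,y),\qquad v(z,w,y)=(z,z^2w,y).$$
These maps normalise $A$ and act on it by the two matrices of Proposition
\ref{key}.\vs

\noindent{\sl 2.} The birational maps that preserve all coordinates except $x_1$
form the group $\PGL_2(K)$, where $K=k(x_2,\dots,x_n)$. Its subgroup
$P_1=\PSL_2(K)$ is infinite and simple, and the quotient $K^*/(K^*)^2$ has exponent
at most $2$. The map $u$ is the square of an element of $\PGL_2(K)$, namely
$(z,w,y)\mapsto(zw,w,y)$. The translation by $(\xi,1)$ is an element of odd order
of $\PGL_2(K)$. So both belong to $P_1$. Exchanging $x_1$ and $x_2$, we find that
$v$ and the translation by $(1,\xi)$ belong to a second infinite simple group $P_2$.

\noindent By (ii), $P_1$ and $P_2$ act trivially on $H_*(M;\F_p)$. The same is then
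true of $\langle A,u,v\rangle$, and Proposition \ref{key} gives
$A\subset\ker\rho$.\vs

\noindent{\sl 3.} The kernel of $\rho$ thus meets $P_1$ non-trivially, so it
contains $P_1$. In particular it contains $(x_1+1,x_2,\dots,x_n)$, which is a
transvection in $\PGL_{n+1}(k)$. The conjugates of a transvection generate
$\PSL_{n+1}(k)$.
\end{proof}

\begin{proof}[{\sl Proof of Theorem \ref{main} and of Corollary \ref{compact}}]
{\sl 1.} We use the following observation from \cite{De}: \emph{a homomorphism
$\varphi$ defined on $\Bir(\P^2_\C)$ and trivial on $\PGL_3(\C)$ is trivial.} Here
is the argument, which rests on a relation of \textsc{Gizatullin} (\cite{Gi1}). Let
$h=(x:x-y:x-z)$. In the chart $x=1$ the map $h\sigma$ reads
$(y,z)\mapsto(1-1/y,\,1-1/z)$, so it has order $3$. Thus
$\varphi(\sigma)^3=\varphi(\sigma)^2=1$, and Theorem \ref{noether} applies.

\noindent Since $\PSL_3(\C)=\PGL_3(\C)$, Theorem \ref{main} now follows from
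Theorem \ref{general}.\vs

\noindent{\sl 2.} The same observation shows that $\Bir(\P^2_\C)$ has no
non-trivial finite quotient, because $\PGL_3(\C)$ is infinite and simple. In case
(a) of the corollary we may replace $M$ by its interior, which is invariant, dense,
and has the same homology. It has finitely many components, so each of them is
preserved. The homology of a component with coefficients in $\F_p$ is a finite
group for every $p$, and Theorem \ref{main} applies. In case (b) each component is
preserved and the action on its homology is trivial, so Theorem \ref{main} applies
again.
\end{proof}

\begin{proof}[{\sl Proof of Corollary \ref{real}}]
For these fields and manifolds, hypotheses (i) and (ii) of Theorem \ref{general}
hold for all large primes. This gives the first assertion. When $k=\R$ and $n=2$,
the kernel contains $\PSL_3(\R)=\PGL_3(\R)$. By \cite{Zi}, the quotient of
$\Bir(\P^2_\R)$ by the normal subgroup generated by $\PGL_3(\R)$ is a direct sum of
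groups of order $2$. By \cite{MS}, the elementary abelian $2$-groups that act
faithfully on a given closed connected manifold have bounded rank. So the image is
finite.
\end{proof}

\begin{proof}[{\sl Proof of Proposition \ref{five}}]
View $\P^5$ as the projective space of symmetric $3\times3$ matrices $Q=(q_{ij})$.
\textsc{Gizatullin} (\cite{Gi2}, see also \cite{Ur}) constructed a homomorphism
$\Phi\colon\Bir(\P^2_\C)\to\Bir(\P^5_\C)$ such that
$$\Phi(g)(Q)=g\,Q\,{}^t\!g\quad\text{for }g\in\PGL_3(\C),\qquad
\Phi(\sigma)(Q)=\Big(\frac{q_{ij}}{q_{ii}\,q_{jj}}\Big).$$
Each of these maps is defined at the generic point of the \textsc{Veronese} surface
$q_{ij}=x_ix_j$, and induces $g$, respectively $\sigma$, on that surface. Hence
$\Phi$ is injective.

\noindent Let $\Omega\subset\P^5(\R)$ be the set of classes of positive definite
matrices. The exponential map on traceless symmetric matrices identifies $\Omega$
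analytically with $\R^5$. The group $\Phi(\PGL_3(\R))$ preserves $\Omega$. We have
$\Phi(\sigma)(Q)=D^{-1}QD^{-1}$ with $D=\mathrm{diag}(q_{11},q_{22},q_{33})$, so the
involution $\Phi(\sigma)$ is regular on $\Omega$ and preserves it. The group
generated by $\PGL_3(\R)$ and $\sigma$ therefore acts on $\Omega$ by analytic
diffeomorphisms. The action is faithful because $\Omega$ is \textsc{Zariski} dense,
and it extends to the one-point compactification of $\Omega$.
\end{proof}

\end{document}
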